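\documentclass{article}

\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Cx}{\mathbb{C}}
\newcommand*{\D}{\mathrm{d}}
\newcommand*{\I}{\mathrm{i}}
\newcommand*{\Spin}{\mathrm{Spin}}
\newcommand*{\vol}{\mathrm{vol}}
\newcommand*{\HF}{\mathrm{HF}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\abs}[1]{\lvert #1 \rvert}
\newcommand*{\norm}[1]{\lVert #1 \rVert}
\let\Re=\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
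\DeclareMathOperator{\pr}{pr}

\title{Floer Homology from Asymptotically Cylindrical Cayley Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a Floer homology whose generators are associative submanifolds near the exceptional set of a resolved $G_2$-orbifold and whose differential counts asymptotically cylindrical Cayley submanifolds. The singular locus is assumed to fibre over the circle with fibres of genus at least two, and we prove that the homology is the symplectic Floer homology of the monodromy. This applies to compact manifolds with holonomy $G_2$ constructed by Joyce and Karigiannis. The main step is a compactness theorem that assumes no bound on curvature or energy. We also relate the analogous count of closed Cayley submanifolds to Seiberg--Witten invariants.
\end{abstract}

\section{Introduction}

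Associative and Cayley submanifolds are two of the calibrated geometries of Harvey and Lawson \cite{HL82}. If $N$ is a $7$-manifold with a coclosed $G_2$-structure, then its associative submanifolds are the critical points of a functional of Chern--Simons type, and the gradient lines are Cayley submanifolds of $\R \times N$. Following \cite{DT98}, Donaldson and Segal \cite{DSe11} proposed that such structures should lead to Floer groups of~$N$. The proposal was developed further by Joyce \cite{Joy18} and by Doan and Walpuski \cite{DW19}.

The local theory is known. McLean \cite{McL98} described the deformations of closed associative and Cayley submanifolds, and Ohst \cite{Ohs15} proved an index formula and generic smoothness for the moduli spaces of asymptotically cylindrical Cayley submanifolds. The obstacle to counting is compactness. A sequence of Cayley submanifolds with bounded volume converges only as currents, and little is known about the singularities of the limit. To our knowledge, no Floer group of this kind has been constructed for a compact manifold with holonomy~$G_2$.

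There are several results near adiabatic limits. Donaldson and Scaduto \cite{DSc20} suggested that associative submanifolds should collapse to gradient cycles, and that these should have a Floer theory reflecting Cayley submanifolds. Dwivedi, Platt, and Walpuski \cite{DPW23} constructed small associative submanifolds in generalised Kummer constructions. Li \cite{Li26} proved that associative cycles of small volume in collapsing K3 fibrations converge weakly to gradient cycles.

In this article, we construct and compute the Floer homology in the following situation. Joyce and Karigiannis \cite{JK21} resolve a $G_2$-orbifold along a $3$-manifold~$L$ by gluing in Eguchi--Hanson spaces of size~$t$, using a nowhere vanishing harmonic $1$-form on~$L$. Suppose that this form is $\D\theta$ for a fibration $\theta \colon L \to S^1$ with fibre~$F$ of genus at least~$2$ and monodromy~$f$. Fix a small~$t$ and perturb the $G_2$-structure generically among coclosed ones. We show that the associative cycles which wind once around the exceptional set are smooth and finite in number, that counting Cayley submanifolds between them defines a differential, and that its homology satisfies
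\begin{equation*}
  \HF^{\mathrm{Cay}} \cong \HF(f, \xi) \, .
\end{equation*}
The right-hand side is the symplectic Floer homology of~$f$, twisted by the periods~$\xi$ of the $4$-form (Theorem~\ref{thm:main}). For the same~$t$, the cyclic covers give the Floer homology of all iterates of~$f$. This is a counterpart in calibrated geometry of the theorem of Dostoglou and Salamon \cite{DSa94} on instantons over mapping tori. Section~\ref{sec:examples} contains the application to compact manifolds with holonomy~$G_2$.

The proof rests on two estimates. In Section~\ref{sec:small}, we show that Cayley cycles of volume $O(t^2)$ converge to pseudoholomorphic curves, which is the Cayley version of Li's theorem. We then prove that near a smooth point of multiplicity one of the limit, the cycles themselves are smooth sphere bundles (Theorem~\ref{thm:regularity}). In Section~\ref{sec:floer}, we use the hyperbolicity of~$F$ to obtain the required volume bound locally for all trajectories, whatever their energy (Proposition~\ref{prop:compact}). In Section~\ref{sec:SW}, we apply the first estimate to closed Cayley submanifolds and obtain Seiberg--Witten invariants modulo~$2$.

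We do not obtain the whole of the proposed theory. We count the Cayley submanifolds that stay in a fixed neighbourhood~$U$ of the exceptional set and whose fundamental group has cyclic image in~$\pi_1(U)$. The first condition is automatic below an energy that is independent of~$t$. The second holds for every Cayley submanifold diffeomorphic to $\R \times S^1 \times S^2$. It is also automatic, even for currents, up to nearly the volume of the sphere bundle over~$F$. Multiple covers are not treated.

\section{Preliminaries}

We first collect some facts about Cayley cycles and describe the $\Spin(7)$-structures that we will use. We then recall the Floer homology of surface diffeomorphisms and prove the basic volume estimates.

\subsection{Cayley Cycles}
\label{subsec:cayley}

We use the sign conventions of \cite{Joy00}, and we do not assume that $\Spin(7)$-structures are torsion-free. The following facts can be found in \cite{HL82}, \cite{McL98}, and \cite{Ohs15}.

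A Cayley plane is determined by any of its $3$-dimensional subspaces. Near a Cayley plane~$V$, the Cayley planes form the zero set of a submersion~$\tau$ from the Grassmannian to a $4$-dimensional vector space~$E_V$. Linearising $\tau$ along a Cayley submanifold~$X$ gives an operator $D \colon \Gamma(\nu X) \to \Gamma(E)$ of Dirac type, and $X$ is \emph{unobstructed} if $D$ is surjective. Unique continuation holds for~$D$, for its adjoint, and for Cayley submanifolds.

A \emph{Cayley cycle} for a $\Spin(7)$-structure~$\Phi$ is a locally integral $4$-current~$T$ without boundary whose tangent planes are Cayley almost everywhere. Its generalised mean curvature is bounded by a multiple of~$\abs{\D\Phi}$. If $\Phi_n \to \Phi$ in $C^4_{\mathrm{loc}}$, then Cayley cycles for~$\Phi_n$ with locally bounded mass have a subsequence that converges, together with the mass measures and the supports, to a Cayley cycle for~$\Phi$. Where the limit is smooth with multiplicity one, the convergence is in $C^2$, by Allard's theorem \cite{All72} and elliptic regularity.

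A $G_2$-structure $\varphi$ on~$N$ is determined by the orientation and its dual $4$-form~$\psi$. It is \emph{coclosed} if $\D\psi = 0$. It defines the $\Spin(7)$-structure $\D s \wedge \varphi + \psi$ on $\R \times N$, and every Cayley plane~$V$ satisfies
\begin{equation}
  \psi \vert_V = \abs{\partial_s^\perp}^2 \, \vol_V \, . \label{eq:energy}
\end{equation}
We call $\mathcal{E}(T) := T(\psi)$ the \emph{energy} of~$T$. A $3$-cycle $Y$ is associative if and only if $\R \times Y$ is Cayley. For smooth~$Y$, we then have $D = \partial_s + \tilde{D}$, and $\tilde{D}$ is self-adjoint if $\D\psi = 0$. We call $Y$ unobstructed if $\tilde{D}$ is invertible. If $\D\psi = 0$ and $X$ is asymptotically cylindrical with unobstructed cross-sections, then $D$ is Fredholm without weights, and we write $\ind X$ for its index.

\subsection{Bundles of Eguchi--Hanson Spaces}
\label{subsec:EH}

Let $(Z, g_Z)$ be the Eguchi--Hanson space, with K\"ahler form~$\omega_1$ and holomorphic symplectic form~$\omega_{\Cx}$. We scale it so that the exceptional sphere~$S$ has area~$1$. The group $\mathrm{U}(2)$ acts on~$Z$, fixing $\omega_1$ and multiplying $\omega_{\Cx}$ by the determinant. If $r$ is the distance to~$S$, then
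\begin{equation*}
  g_Z = \D r^2 + f_1(r)^2 (\sigma_1^2 + \sigma_2^2) + f_2(r)^2 \sigma_3^2
\end{equation*}
in a left-invariant coframe $(\sigma_i)$, with $f_1', f_2' > 0$ for $r > 0$. So $r^2$ is a smooth convex function whose Hessian is positive definite off~$S$ (cf.~\cite{TW18}).

Let $(B, g)$ be an oriented Riemannian $4$-manifold with a self-dual symplectic form~$\beta$, and let $a := \abs{\beta} / \sqrt{2}$. Then $\beta / a$ is the K\"ahler form of an orthogonal almost complex structure~$J$. Fix a principal $\mathrm{U}(2)$-bundle with connection whose determinant is identified with the canonical bundle of~$J$. Let $\varpi \colon W \to B$ and $Q \subseteq W$ be the associated bundles with fibres $Z$ and~$S$. We extend vertical forms using the connection, and we omit $\varpi^\ast$ from the notation. For $t > 0$, let
\begin{equation}
  \Phi_t := \tfrac{1}{2} (\beta / a + t^2 a \, \omega_1)^2 + t^2 a \Re(\beta_{\Cx} \wedge \omega_{\Cx}) \, , \label{eq:model}
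\end{equation}
where $\beta_{\Cx}$ is the $(2,0)$-form of a local unitary coframe of~$B$. This is a globally defined $\Spin(7)$-structure with metric $g_t = g + t^2 a \, g_Z$. For a surface $\Sigma \subseteq B$, the sphere bundle $Q \vert_\Sigma$ is Cayley if and only if $\Sigma$ is $J$-holomorphic.

Norms and masses refer to~$g_t$. We write
\begin{equation*}
  d := t r \quad \text{and} \quad h := d + t \, .
\end{equation*}
On $\{d \le 1\}$, the metric $g_t$ has bounded geometry at the scale~$h$, and $\abs{\nabla \Phi_t} \le C$. The constants $C$ and $c$ are independent of~$t$. The estimates of this section and the next are local on~$B$. They hold uniformly when the above data vary in a compact family, since in each argument by sequences we may let the data converge.

\begin{definition} \label{def:adiabatic}
Let $0 < \rho \le \eps$ and $0 < t \le \eps \rho$. A $\Spin(7)$-structure~$\Phi$ on $\{d \le \rho\}$ is \emph{$\eps$-adiabatic} if $\abs{\Phi - \Phi_t} < \eps$ everywhere and
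\begin{equation*}
  t^j \abs{\nabla^j (\Phi - \Phi_t)} < \eps \quad \text{on $\{d \le t / \eps\}$ for $j \le 4$.}
\end{equation*}
Its Cayley cycles are understood to be cycles in~$W$ with support in $\{d \le \rho\}$.
\end{definition}

A multiple of an equivariant Thom form of $S \subseteq Z$ defines a closed $2$-form~$\eta$ on~$W$ with fibrewise compact support and $\int_S \eta = 1$. Note that $\abs{\eta} \le C t^{-2}$.

\begin{lemma} \label{lem:forms}
On $\{d \le 1\}$, there are a $1$-form $\varrho_1$ and a $3$-form $\varrho_3$ of norm $O(h)$ such that
\begin{equation*}
  t^2 a \, \omega_1 = t^2 a \, \eta + \D\varrho_1 + O(h) \quad \text{and} \quad \Phi_t = \vol_B + t^2 \beta \wedge \eta + \D\varrho_3 + O(h) \, .
\end{equation*}
\end{lemma}

\begin{proof}
The forms $\omega_1 - \eta \vert_Z$, $\omega_{\Cx}$, and $\vol_Z$ on~$Z$ are bounded and exact. Since $Z$ is asymptotically conical, they have primitives of norm $O(1 + r)$, which we make equivariant by averaging. Expand \eqref{eq:model} as
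\begin{equation*}
  \Phi_t = \vol_B + t^2 \beta \wedge \omega_1 + t^2 a \Re(\beta_{\Cx} \wedge \omega_{\Cx}) + t^4 a^2 \, \vol_Z \, .
\end{equation*}
Substituting the primitives into $t^2 a \, \omega_1$ and into the last three terms gives $\varrho_1$ and~$\varrho_3$, of norm $O(t (1 + r)) = O(h)$. Their vertical derivatives give the required terms. The derivatives of the coefficients contribute $O(h)$, the curvature of the connection contributes $O(h^2)$, and the non-vertical part of $t^2 \eta$ is $O(t)$.
\end{proof}

\subsection{Floer Homology of Surface Diffeomorphisms}
\label{subsec:HF}

Here we recall symplectic Floer homology in terms of mapping tori (see \cite{DSa94}, \cite{Cot10}). Let $\theta \colon L \to \R / \Z$ be an oriented bundle with closed connected fibre~$F$ of genus at least~$2$ and monodromy~$f$. Let $\omega'$ be a closed $2$-form that is positive on the fibres, let $\xi := [\omega']$, and let $R$ be the vector field in the kernel of $\omega'$ with $\D\theta(R) = 1$. Choose an $\R$-invariant almost complex structure~$J'$ on $\R \times L$ with $J' \partial_s = R$ that restricts to positively oriented complex structures on the fibres.

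Let $\Lambda$ be the field of formal sums $\sum_i q^{\lambda_i}$ over~$\Z / 2$ with real exponents $\lambda_i \to \infty$. For generic $\omega' \in \xi$ and~$J'$, the Floer complex is the $\Lambda$-vector space generated by the orbits of~$R$ of period~$1$. Its differential counts the $J'$-holomorphic sections~$\Sigma$ of $\R \times L \to \R \times \R / \Z$ of index~$1$, with weights $q^{\int_\Sigma \omega'}$. The homology depends only on $f$ and~$\xi$, and we denote it by $\HF(f, \xi)$. It splits over the free homotopy classes of orbits, which correspond to the Nielsen classes of~$f$. The Euler characteristic of each summand is the fixed point index of the class.

\subsection{Volume Estimates}

To a Cayley cycle~$T$ we associate a measure and a closed $2$-current on~$B$,
\begin{equation*}
  \mu_T := t^{-2} \varpi_\ast \norm{T} \quad \text{and} \quad \Gamma_T(\alpha) := T(\alpha \wedge \eta) \, .
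\end{equation*}
They satisfy $\norm{\Gamma_T} \le C \mu_T$. The next lemma says in particular that $\Gamma_T$ is almost $J$-holomorphic.

\begin{lemma} \label{lem:volume}
Let $T$ be a Cayley cycle for an $\eps$-adiabatic structure, where $\eps$ is small, and let $\chi \ge 0$ be a compactly supported function on~$B$.
\begin{compactenum}[(i)]
  \item If $x \in \spt T$ and $\kappa \le c h(x)$, then $\norm{T}(B_\kappa(x)) \ge c \kappa^4$.
  \item If $\varpi_\ast T = 0$, then
  \begin{equation*}
    \abs{\mu_T(\chi) - \Gamma_T(\chi \beta)} \le C t^{-2} \int (\eps \chi + h \abs{\D\chi}) \, \D\norm{T} \, .
  \end{equation*}
  \item If $\alpha$ is a $2$-form on~$B$ whose comass is pointwise at most $a \chi$, then
  \begin{equation*}
    \Gamma_T(\alpha) \le \mu_T(\chi) + C t^{-2} \int h (\abs{\alpha} + \abs{\nabla \alpha}) \, \D\norm{T} \, .
  \end{equation*}
\end{compactenum}
\end{lemma}

\begin{proof}
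In normal coordinates on $B_{c h(x)}(x)$, the form $\Phi$ is close to a constant form, which is then at least $\frac{1}{2}$ on the tangent planes of~$T$. By Stokes' Theorem and the isoperimetric inequality, $m(\kappa) := \norm{T}(B_\kappa(x))$ satisfies $m \le C (m')^{4/3}$. Integrating gives~(i).

For (ii), note that $\Phi_t = 1 + O(\eps)$ on the tangent planes of~$T$ and that $h \le 2 \eps$. Insert Lemma~\ref{lem:forms} into $T(\chi \Phi_t)$ and integrate the term with $\D\varrho_3$ by parts.

A $2$-form of comass at most~$1$ on~$\R^4$ is a convex combination of K\"ahler forms~$\gamma$ of orthogonal complex structures of either orientation. The form $\gamma \wedge \omega_1 = \frac{1}{4} ((\gamma + \omega_1)^2 - (\gamma - \omega_1)^2)$ has comass at most~$1$ by Wirtinger's inequality. So $T((\alpha / a) \wedge t^2 a \, \omega_1) \le t^2 \mu_T(\chi)$, and (iii) follows from Lemma~\ref{lem:forms} in the same way.
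\end{proof}

\section{Cayley Cycles of Small Volume}
\label{sec:small}

In this section, $T_n$ is a sequence of Cayley cycles for $\eps_n$-adiabatic structures with parameters~$t_n$, where $\eps_n \to 0$. We write $\mu_n$ and $\Gamma_n$ for $\mu_{T_n}$ and~$\Gamma_{T_n}$. We find a limit curve in Section~\ref{subsec:limit} and recover the shape of~$T_n$ from it in Section~\ref{subsec:regularity}. In Section~\ref{subsec:exact}, we treat structures for which the correspondence with curves is exact.

\subsection{Limit Curve}
\label{subsec:limit}

A \emph{$J$-holomorphic cycle} is a locally finite sum of possibly singular $J$-holomorphic curves with positive integer multiplicities.

\begin{proposition} \label{prop:limit}
If the measures $\mu_n$ are locally bounded, then there is a $J$-holomorphic cycle~$\Gamma$ such that $\Gamma_n \to \Gamma$ and $\mu_n \to a \norm{\Gamma}$ along a subsequence.

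The same holds in $T_p B = \Cx^2$ if we first dilate by $1 / r_n$ about points $y_n \to p$ and divide $\mu_n$ by~$r_n^2$, provided that $r_n \to 0$ and $t_n / r_n \to 0$.
\end{proposition}

\begin{proof}
Put $r_n := 1$ in the first case, and work over a ball of radius comparable to~$r_n$. At points of $\spt T_n$, Lemma~\ref{lem:volume}\,(i) gives $\min(c h, r_n)^4 \le C t_n^2 r_n^2$. Hence $h / r_n \to 0$. The current $\varpi_\ast T_n$ is an integer multiple of the ball and has mass $o(r_n^4)$, so it vanishes. Therefore the error terms in Lemma~\ref{lem:volume}\,(ii) and~(iii) tend to~$0$ after the dilation. Subsequential limits $\Gamma$ and $\mu$ thus satisfy
\begin{equation*}
  a \norm{\Gamma} \le \mu = \Gamma \mathbin\llcorner \beta \, .
\end{equation*}
The comass of $\beta$ is~$a$, and it is attained exactly on complex lines. So $\mu = a \norm{\Gamma}$, and $\Gamma$ is a closed positive current of type $(1,1)$. An integral current of this kind is a $J$-holomorphic cycle \cite{RT09}. By the rectifiable slices theorem \cite{Whi99}, it remains to show that almost every slice of~$\Gamma$ by coordinate $2$-planes is a sum of point masses with integer weights.

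We now work in the dilated metric and write $t_n$ for $t_n / r_n$. For almost every plane~$\Pi$, there is a subsequence along which the slices of $\Gamma_n$ converge to the slice~$\sigma$ of~$\Gamma$ and the slices $\Sigma_n$ of~$T_n$ by $\varpi^{-1}(\Pi)$ have mass $O(t_n^2)$. This follows from flat convergence and Fatou's Lemma. Fix a centre in~$\Pi$. For almost every small disc~$\Delta$ with that centre, the boundary of $\Sigma_n \mathbin\llcorner \varpi^{-1}(\Delta)$ has length $O(t_n^2)$ along a further subsequence. The geometry is bounded at the scale~$t_n$, so this boundary has an integral filling of area $O(t_n^4)$, on which $\eta$ has integral $O(t_n^2)$. Over a ball in~$B$, the periods of $\eta$ are integers. Hence $\sigma(\Delta) \in \Z$. As this holds for almost every radius about every centre, $\sigma$ has the required form.
\end{proof}

\subsection{Regularity}
\label{subsec:regularity}

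We begin by classifying the limits that can occur at the scale~$t$.

\begin{lemma} \label{lem:liouville}
Let $T$ be a Cayley cycle in $\Cx^2 \times Z$ for the product structure \eqref{eq:model}, with $t = 1$ and constant~$a$. Suppose that $r$ is bounded on $\spt T$ and that $\mu_T(B_R(0)) \le \Theta \pi a R^2$ for large~$R$. Then $T = \Sigma \times S$ for an algebraic curve~$\Sigma$ of degree at most~$\Theta$, counted with multiplicities.
\end{lemma}

\begin{proof}
Let $u := r^2$, and let $\Delta_T u \ge 0$ be the trace of its Hessian on the tangent planes of~$T$. Since $T$ is calibrated, it is stationary. The first variation along $\chi^2 u \nabla u$ and the Cauchy--Schwarz inequality give
\begin{equation*}
  \int \chi^2 u \, \Delta_T u \, \D\norm{T} \le \int u^2 \abs{\D\chi}^2 \, \D\norm{T} \, .
\end{equation*}
The right-hand side tends to~$0$ for logarithmic cut-off functions on~$\Cx^2$, because the mass grows quadratically. So almost every tangent plane off $\Cx^2 \times S$ is the factor~$\Cx^2$. On $\Cx^2 \times S$, the form $\omega_{\Cx}$ restricts to zero, so almost every tangent plane there is also complex. In particular, $\vol_{\Cx^2}$ is non-negative on~$T$.

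Now $\varpi_\ast T$ is a constant multiple of~$\Cx^2$, and it vanishes by the growth bound. So $\vol_{\Cx^2}$ vanishes on almost all tangent planes, and $T$ is supported in $\Cx^2 \times S$. It is a divisor there by King's theorem \cite{Kin71}, and no component dominates~$\Cx^2$. Hence $T = \Sigma \times S$. A curve with quadratic area growth is algebraic, and its area ratios tend to its degree \cite{Sto64}.
\end{proof}

\begin{definition} \label{def:standard}
Let $x \in \spt T$. Use normal coordinates at $\varpi(x)$, trivialise $W$ radially, and dilate by~$1 / t$. We say that $T$ is \emph{$\delta$-standard at~$x$} if, over the ball of radius $1 / \delta$, it is a single normal graph of multiplicity one and $C^2$-norm at most~$\delta$ over $\ell \times S$, for some complex line~$\ell$. It is \emph{$\delta$-standard} if this holds for all $x \in \spt T$.
\end{definition}

For small~$\delta$, the lines $\ell$ of a $\delta$-standard cycle~$T$ patch together, by a partition of unity, to an embedded surface $\Sigma \subseteq B$ with nearly complex tangent planes. Then $T$ is a normal graph over~$Q \vert_\Sigma$.

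\begin{theorem} \label{thm:regularity}
Suppose that $\Gamma_n \to \Gamma$ as in the first part of Proposition~\ref{prop:limit}. Let $x_n \in \spt T_n$ with $\varpi(x_n) \to p$. Then $p \in \spt \Gamma$. If $\Gamma$ has multiplicity one at~$p$ and $\delta > 0$, then $T_n$ is $\delta$-standard at~$x_n$ for large~$n$.
\end{theorem}

\begin{proof}
We may pass to subsequences and assume that the multiplicity~$\nu$ of $\Gamma$ at~$p$ is $0$ or~$1$. Choose $r_0$ such that $a \norm{\Gamma}$ gives mass at most $(\nu + \frac{1}{4}) \pi a(p) R^2$ to the closed ball of radius $R$ about~$p$ for all $R \le r_0$. Call a pair $(y, R)$ \emph{bad} if $\dist(y, \varpi(x_n)) \le \sqrt{t_n}$, $R \le r_0$, and
\begin{equation*}
  \mu_n(B_R(y)) > (\nu + \tfrac{1}{2}) \pi a(p) R^2 \, .
\end{equation*}
Let $r_n \ge 0$ be the supremum of the radii of bad pairs. Then $r_n \to 0$ by the convergence of~$\mu_n$.

We claim that $r_n = O(t_n)$. Otherwise, we may assume that $t_n / r_n \to 0$. Choose bad pairs $(y_n, R_n)$ with $R_n / r_n \to 1$, and dilate by $1 / r_n$ about~$y_n$. The dilated measures are locally bounded, so Proposition~\ref{prop:limit} gives a holomorphic cycle in~$\Cx^2$. Its area ratio is at most $\nu + \frac{1}{2}$ for all radii greater than~$1$, and at least $\nu + \frac{1}{2}$ for the closed unit ball. By monotonicity, the ratio equals $\nu + \frac{1}{2}$ for all large radii. But it tends to an integer, namely the degree. This proves the claim.

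If $x \in \spt T_n$ lies over the ball of radius $\sqrt{t_n}$ about $\varpi(x_n)$ and $c h(x) > r_n$, then Lemma~\ref{lem:volume}\,(i) gives $h(x)^4 \le C t_n^2 h(x)^2$. So $h = O(t_n)$ on this part of $\spt T_n$. After dilating by $1 / t_n$, the cycles $T_n$ therefore converge to a non-zero cycle that satisfies the hypotheses of Lemma~\ref{lem:liouville} with $\Theta = \nu + \frac{1}{2}$. Hence $\nu = 1$, and the limit is $\ell \times S$ with multiplicity one. So the convergence is in $C^2$ over every bounded set.
\end{proof}

\subsection{Exact Correspondence}
\label{subsec:exact}

For an embedded pseudoholomorphic curve~$\Sigma$, we write $D_\Sigma$ for the normal Cauchy--Riemann operator.

\begin{proposition} \label{prop:exact}
Let $\delta$ be small, and let $\eps$ be small in terms of~$\delta$. Let $\Phi$ be $\eps$-adiabatic, and let $J'$ be an almost complex structure on~$B$ with $\abs{J' - J} \le \eps$ such that the preimage in $T Q$ of every $J'$-complex line is Cayley.

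Then every $\delta$-standard Cayley submanifold is of the form $X = Q \vert_\Sigma$ for an embedded $J'$-holomorphic curve~$\Sigma$. The operators $D$ and~$D_\Sigma$, as maps $W^{1,2} \to L^2$, have isomorphic kernels and isomorphic cokernels.
\end{proposition}

\begin{proof}
We work in the dilated charts of Definition~\ref{def:standard}, with a coordinate $z = z_1 + \I z_2$ on~$\ell$ and $\abs{z} < R := 1 / (2 \delta)$. The normal bundle of $\ell \times S$ is $\ell^\perp \oplus \mathcal{O}(-2)$. After identifying it with~$E$, the linearised operator of the product structure is
\begin{equation*}
  D_0 = \partial_{z_1} + \I \partial_{z_2} + D_S \, .
\end{equation*}
Here $D_S$ is a self-adjoint, antilinear elliptic operator on~$S$ whose kernel consists of the holomorphic normal fields (cf.~\cite[Lemma~5.11]{CHNP15}). So $\ker D_S = \ell^\perp$, and
\begin{equation*}
  D_0^\ast D_0 = D_0 D_0^\ast = - \partial_{z_1}^2 - \partial_{z_2}^2 + D_S^2 \, .
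\end{equation*}
Call a section \emph{reduced} if it is orthogonal to $\ker D_S$ on each sphere. The operator $D_0$ preserves reduced sections, and compactly supported reduced sections satisfy
\begin{equation}
  \norm{u'}_{W^{1,2}} \le C \norm{D_0 u'}_{L^2} = C \norm{D_0^\ast u'}_{L^2} \, . \label{eq:gap}
\end{equation}

Write $X$ as the graph of $u = \bar{u} + u'$, where $\bar{u} \colon \ell \to \ell^\perp$ and $u'$ is reduced. The Cayley equation $\mathcal{F}(u) = 0$ is of first order, and the derivative of $\mathcal{F}$ with respect to the $1$-jet is within $O(\delta)$ of~$D_0$. Let $b(z) \colon \ell \to \ell^\perp$ be the small antilinear map for which the graph of $\D\bar{u} - b$ is $J'$-complex at $(z, \bar{u}(z))$. By hypothesis, $\mathcal{F}$ vanishes on this corrected jet along the whole sphere. So $\mathcal{F}(\bar{u}) = \hat{b} + O(\delta \abs{b})$, where $\hat{b} := 2 b(\partial_{z_1}) \in \ker D_S$. Hence
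\begin{equation*}
  0 = \hat{b} + D_0 u' + O(\delta) (\abs{b} + \abs{u'} + \abs{\nabla u'}) \, .
\end{equation*}
The first two terms are orthogonal on each sphere. It follows that
\begin{equation*}
  \int_S (\abs{b}^2 + \abs{D_0 u'}^2) \le C \delta^2 \int_S (\abs{u'}^2 + \abs{\nabla u'}^2) \, .
\end{equation*}
Applying \eqref{eq:gap} to $\chi u'$ for a cut-off function $\chi(z)$, we get
\begin{equation}
  \int \chi^2 (\abs{u'}^2 + \abs{\nabla u'}^2) \le C \int \abs{\D\chi}^2 \abs{u'}^2 \, . \label{eq:reverse}
\end{equation}

To compare different charts, project $X$ fibrewise to~$Q$. Let $e \colon X \to [0, \infty)$ be the sum of~$r$ and the largest angle between a vertical tangent vector of~$Q$ and the tangent plane of the projection. If $u = (v, w)$ with respect to $\ell^\perp \oplus \mathcal{O}(-2)$, then $e$ is comparable to $\abs{w} + \abs{\nabla_S v}$. So $e \le C (\abs{u'} + \abs{\nabla u'})$, and $\int_S \abs{u'}^2 \le C \int_S e^2$ by the Poincar\'e inequality. By \eqref{eq:reverse}, the function $I(\kappa) := \int_{\abs{z} < \kappa} e^2$ satisfies $I(\kappa) \le C \kappa^{-2} I(2 \kappa)$.

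Let $m < \infty$ be the supremum of $\int e^2$ over the unit balls of~$X$. In every chart,
\begin{equation*}
  I(R / 4) \le C R^{-4} I(R) \le C R^{-2} m \, .
\end{equation*}
So $m \le C \delta^2 m$, and hence $e = 0$. Therefore $u' = 0$ and $b = 0$, which means that $X = Q \vert_\Sigma$ for a $J'$-holomorphic curve~$\Sigma$.

Differentiating the hypothesis gives $D(\varpi^\ast n) = \iota(D_\Sigma n)$ for normal fields~$n$ of~$\Sigma$. Here $\iota$ is pointwise on~$\Sigma$ and is close in each chart to the inclusion of $\ker D_S$. So $D$ is block triangular. Its diagonal entries are $D_\Sigma$ and an operator~$D'$ between the fibrewise orthogonal complements. In each chart, $D'$ and its adjoint are first-order perturbations of size $O(\delta)$ of $D_0$ and $D_0^\ast$ on reduced sections. Using a partition of unity with gradients $O(\delta)$, we obtain the estimate \eqref{eq:gap} for both operators on all of~$X$. Thus $D'$ is invertible, which proves the last assertion.
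\end{proof}

\section{Floer Homology}
\label{sec:floer}

We state the main theorem in Section~\ref{subsec:statement}. The remaining subsections prove compactness, transversality, and invariance, and then compute the homology.

\subsection{The Floer Complex}
\label{subsec:statement}

Let $(L, g)$ be a closed oriented Riemannian $3$-manifold. Let $\theta \colon L \to \R / \Z$ be a harmonic submersion with connected fibre~$F$ of genus at least~$2$ and monodromy~$f$. We apply Section~\ref{subsec:EH} to
\begin{equation*}
  B := \R \times L \quad \text{and} \quad \beta := \D s \wedge \D\theta + \omega \, , \quad \text{where $\omega := \mathord\ast \D\theta$,}
\end{equation*}
with a bundle and connection pulled back from~$L$. Then $a = \abs{\D\theta}$, and the fibres of $(s, \theta)$ are $J$-holomorphic. We write $\{d \le \rho\} = \R \times U$, and we also write $Q$ for the sphere bundle over~$L$. A $G_2$-structure is \emph{$\eps$-adiabatic} if $\D s \wedge \varphi + \psi$ is. If it is coclosed, then the class $[\psi] \in H^4(U; \R)$ is determined by its \emph{period class} $\xi \in H^2(L; \R)$, defined by
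\begin{equation*}
  \int_{Q \vert_\Sigma} \psi = t^2 \xi([\Sigma]) \, .
\end{equation*}

Let $L_k$ and $U_k$ be the $k$-fold cyclic covers defined by~$\theta$. A cycle~$T$ in $\R \times U_k$ has \emph{degree one} if $\varpi_\ast T = 0$ and $(s, \theta)_\ast \Gamma_T$ is the fundamental cycle of $\R \times \R / k \Z$. A $3$-cycle $Y$ in~$U_k$ has degree one if $\R \times Y$ has. This means that $Y$ is homologous to $Q \vert_\gamma$ for a loop~$\gamma$ that winds once around~$L_k$.

\begin{definition}
A \emph{trajectory} is a connected, asymptotically cylindrical Cayley submanifold $X \subseteq \R \times U_k$ of degree one such that $\pi_1(X) \to \pi_1(U_k)$ has cyclic image. A coclosed $G_2$-structure on~$U_k$ is \emph{regular} if all its associative submanifolds of degree one and all its trajectories are unobstructed.
\end{definition}

\begin{theorem} \label{thm:main}
Let $A < \int_F \omega$. There is an $\eps > 0$ with the following property. Let $\varphi_0$ be a coclosed $\eps$-adiabatic $G_2$-structure on~$U$ with period class~$\xi$, and let $k \ge 1$. Consider the coclosed $\eps$-adiabatic $G_2$-structures on~$U_k$ whose period class is the pull-back of~$\xi$. The regular ones form a residual subset, and each of them has the following properties.
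\begin{compactenum}[(i)]
  \item There are finitely many associative cycles of degree one. Each is an embedded $S^1 \times S^2$ with multiplicity one.
  \item Every Cayley cycle of degree one with energy at most $A t^2$ and uniformly bounded mass over the unit intervals of~$\R$ is a trajectory.
  \item Up to translation, there are finitely many trajectories of index~$1$ below any given energy.
  \item Define an endomorphism of the $\Lambda$-vector space generated by the submanifolds in \textup{(i)} by
  \begin{equation*}
    \partial Y_- := \sum_{X} q^{\mathcal{E}(X) / t^2} \, Y_+(X) \, ,
  \end{equation*}
  where $X$ runs over the trajectories of index~$1$ with negative end~$Y_-$, up to translation, and $Y_+(X)$ is the positive end. Then $\partial^2 = 0$.
  \item The homology of $\partial$ is isomorphic to $\HF(f^k, \xi)$. The isomorphism respects the splittings over free homotopy classes of loops in~$L_k$.
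\end{compactenum}
\end{theorem}

\subsection{Compactness}

The following proposition assumes neither genericity nor closedness. For trajectories, it uses the fact that the area form of the hyperbolic plane has a bounded primitive, as in Gromov's K\"ahler hyperbolicity \cite{Gro91}.

\begin{proposition} \label{prop:compact}
For every small $\delta > 0$, there is an $\eps_1 > 0$ such that the following holds for all~$k$ and all $\eps_1$-adiabatic $\Spin(7)$-structures $\Phi$ on $\R \times U_k$. Let $T$ be a Cayley cycle of degree one with uniformly bounded mass over the unit intervals of~$\R$. Suppose that
\begin{compactenum}[(a)]
  \item $T$ is a trajectory, or
  \item $T$ is $\R$-invariant, or
  \item $\Phi = \D s \wedge \varphi + \psi$ is $\R$-invariant and $\mathcal{E}(T) \le A t^2$.
\end{compactenum}
Then $T$ is a connected $\delta$-standard submanifold, and $\pi_1(T) \to \pi_1(U_k)$ has cyclic image.
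\end{proposition}

\begin{proof}
\emph{Step 1: a local volume bound.} Let $m < \infty$ be the supremum of $\mu_T$ over the preimages of the squares of side $\frac{1}{8}$ in $\R \times \R / k \Z$. Given such a square, let $\Delta$ be the concentric square of side~$\frac{1}{2}$. Choose cut-off functions $\chi$ and $\chi'$ of $(s, \theta)$, supported in~$\Delta$, with $\chi = 1$ on the small square and $\chi' = 1$ on $\spt \chi$. Since $T$ has degree one, Lemma~\ref{lem:volume}\,(ii) gives
\begin{equation}
  \mu_T(\chi) \le 1 + \Gamma_T(\chi \omega) + C \eps_1 m \, . \label{eq:local}
\end{equation}
In case~(b), we have $\Gamma_T(\chi \omega) = 0$. In case~(c), restricting Lemma~\ref{lem:forms} to $\{s = 0\}$ gives $\psi = t^2 \omega \wedge \eta + \D\varrho_3 + O(\eps_1)$ on~$U_k$. So \eqref{eq:energy} implies
\begin{equation}
  \Gamma_T(\chi \omega) \le A + C \eps_1 m \, . \label{eq:low}
\end{equation}
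In both cases, it follows that $m \le C$ for small~$\eps_1$.

Now consider case~(a). The form $\D\theta$ is not exact on~$T$, since the degree is not zero. So the cyclic image of $\pi_1(T)$ meets $\pi_1(F)$ trivially. Hence each component of the part of~$T$ over~$\Delta$ lifts to the bundle over $\Delta \times \tilde{F}$, where $\tilde{F}$ is the universal cover of~$F$. We choose one lift of each component and work upstairs, where Lemma~\ref{lem:volume} holds with the same constants. On $\Delta \times F$, the form $\omega$ is cohomologous to a multiple of a hyperbolic area form. So upstairs $\omega = \D\alpha$ with $\abs{\alpha} + \abs{\nabla \alpha} \le C$.

Let $v$ be a unit vector, and let $v_0$ be its component orthogonal to the fibre of $(s, \theta)$. On $v \wedge J v$, the form $\beta$ equals~$a$, the form $\D s \wedge \D\theta$ equals $a \abs{v_0}^2$, and $\D\chi \wedge \alpha$ is bounded by $C \abs{v_0}$. So for every $\sigma > 0$, there is a constant $K_\sigma$ such that
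\begin{equation*}
  \gamma := \sigma \beta + K_\sigma \, \D s \wedge \D\theta + \D\chi \wedge \alpha
\end{equation*}
is at least $\frac{1}{2} \sigma a$ on all complex lines. Since $\beta$ attains its comass only on complex lines, $\beta - c_\sigma \gamma$ has comass at most~$a$ for some $c_\sigma > 0$. Apply Lemma~\ref{lem:volume}\,(iii) to $\chi' (\beta - c_\sigma \gamma)$ and Lemma~\ref{lem:volume}\,(ii) to~$\chi'$. This gives $\Gamma_T(\chi' \gamma) \ge - C_\sigma \eps_1 m$. As $\Gamma_T$ is closed, we get
\begin{align*}
  \Gamma_T(\chi \omega) = - \Gamma_T(\D\chi \wedge \alpha) &= - \Gamma_T(\chi' \gamma) + \sigma \Gamma_T(\chi' \beta) + K_\sigma \Gamma_T(\chi' \, \D s \wedge \D\theta) \\
  &\le (C_\sigma \eps_1 + C \sigma) m + K_\sigma \, .
\end{align*}
Choose first $\sigma$ and then $\eps_1$ small. Then \eqref{eq:local} again gives $m \le C$, independently of $t$, $k$, and the energy.

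\emph{Step 2: the limit is a section.} Take any sequence $T_n$ as in the proposition with $\eps_1 \to 0$, where $k$ may vary, and any points $x_n \in \spt T_n$. Pull back to the infinite cyclic cover, which lies over $\R^2 \times F$, and translate so that $\varpi(x_n)$ stays bounded. By Step~1 and Proposition~\ref{prop:limit}, a subsequence has a limit~$\Gamma$, whose intersection number with the fibres is~$1$. By positivity of intersections, $\Gamma$ is the sum of a smooth section with multiplicity one and a locally finite collection of fibres.

We claim that there are no fibres. In case~(b), this follows from $\R$-invariance. In case~(c), it follows from \eqref{eq:low}, since $\omega$ is non-negative on complex lines and $A < \int_F \omega$. In case~(a), suppose that $p$ lies on a fibre contained in~$\Gamma$ but not on the section. Choose $x_n' \in T_n$ with $\varpi(x_n') \to p$. Lift to $\Delta \times \tilde{F}$ as in Step~1 in such a way that the lifts of $\varpi(x_n')$ converge to a point~$\tilde{p}$. The lifted cycles have a limit~$\tilde{\Gamma}$ of finite mass, which contains $\tilde{p}$ by Theorem~\ref{thm:regularity}. Its support projects into $\spt \Gamma$. So $\tilde{\Gamma}$ contains an open subset of the fibre $\tilde{F}$ through~$\tilde{p}$, and hence all of it. This is impossible, since $\tilde{F}$ has infinite area.

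\emph{Step 3: conclusion.} By Theorem~\ref{thm:regularity}, $T_n$ is $\delta$-standard at~$x_n$ for large~$n$. The sequences were arbitrary, so $T$ is $\delta$-standard once $\eps_1$ is small.

The component of~$T_n$ through~$x_n$ has a non-zero limit contained in the section~$\Gamma$. This limit is~$\Gamma$, so the degree of the component tends to~$1$. The degrees of all components add up to~$1$, and hence $T$ is connected for small~$\eps_1$.

Finally, Step~2 and Theorem~\ref{thm:regularity} show that over each square, $\varpi(T)$ is Hausdorff close to a section. Patch these sections by taking centres of mass in the fibres. Then $\varpi \vert_T$ is homotopic to a map that factors through $\R \times \R / k \Z$, so the image of $\pi_1(T)$ is cyclic.
\end{proof}

We now fix the constants for the proof of Theorem~\ref{thm:main}. For $\lambda \in [0, 1]$, let $a_\lambda := (1 - \lambda) a + \lambda$. With respect to the splitting $T L = \ker \omega \oplus \ker \D\theta$, let
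\begin{equation*}
  g^\lambda := a_\lambda^{-2} \, \D\theta^2 + (a / a_\lambda) \, g \vert_{\ker \D\theta} \, .
\end{equation*}
Then $g^0 = g$, and $g^\lambda$ satisfies $\mathord\ast \D\theta = \omega$ and $\abs{\D\theta} = a_\lambda$. Choose $\delta$ and $\eps_1$ such that Propositions~\ref{prop:exact} and~\ref{prop:compact} hold for all these metrics. Every structure used below is $C \eps$-adiabatic with respect to some~$g^\lambda$, with $C$ independent of $\eps$, $t$, and~$k$. We take $\eps := \eps_1 / C$.

From now on, $t$ and $k$ are fixed. By Proposition~\ref{prop:compact} and elliptic regularity, all trajectories have uniform $C^\infty$ bounds and tubular neighbourhoods of uniform size, and they stay away from $\partial U_k$. The associative cycles of degree one form a compact set of submanifolds. Each is a graph over $Q \vert_\gamma \cong S^1 \times S^2$ for some embedded loop~$\gamma$.

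\subsection{Varying the \texorpdfstring{$G_2$}{G2}-Structure}

The perturbations used in \cite{Ohs15} are neither closed nor $\R$-invariant. Here we show that exact perturbations of~$\psi$ are enough.

\begin{proposition} \label{prop:generic}
A generic structure in Theorem~\ref{thm:main} is regular.
\end{proposition}

\begin{proof}
By the Sard--Smale Theorem, it suffices to show that no non-zero element of the cokernel is orthogonal to all variations of the equation that come from exact variations $\dot{\psi}$. We use that a $4$-form given along a submanifold, with vanishing pull-back, extends to an exact form supported nearby.

The equation for an associative submanifold~$Y$ is $(v \mathbin\lrcorner \psi) \vert_Y = 0$ for all normal vectors~$v$, and $\dot{\psi}$ can be prescribed freely along~$Y$. This settles the associative submanifolds (cf.~\cite{Joy18}, \cite{DW19}), and hence also the $\R$-invariant trajectories.

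Let $X$ be any other trajectory, with ends~$Y_\pm$, and let $e \ne 0$ lie in the kernel of~$D^\ast$. The section $\partial_s^\perp \in \ker D$ is not identically zero. By unique continuation, there is a small ball $O \subseteq X$, far along an end, on whose closure $e$, $\partial_s^\perp$, and $\partial_s^\top$ do not vanish. Shrinking $O$, we may assume that the projection $\pr \colon X \to U_k$ embeds a neighbourhood of~$\bar{O}$ with image disjoint from~$Y_\pm$. Then $K := \pr^{-1}(\pr \bar{O}) \setminus \bar{O}$ is compact.

We claim that $\pr O \not\subseteq \pr K$. The image of $K \cap \{\partial_s^\perp = 0\}$ is compact and has $4$-dimensional measure zero. The rest of~$K$ is covered by countably many compact balls that are embedded by~$\pr$. If the claim fails, then by Baire's Theorem some open subset of~$O$ is mapped into~$X$ by $x \mapsto x + \sigma(x) \partial_s$, where $\sigma$ is smooth and nowhere zero. The tangent planes at corresponding points are Cayley and share the subspace $\ker \D\sigma$. So they are equal, and $\sigma$ is locally constant. By unique continuation, $X$ is invariant under a non-zero translation. This contradicts $0 < \mathcal{E}(X) < \infty$.

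So we may shrink $O$ until perturbations supported near $\pr O$ affect $X$ only near~$O$. Let $V$ be a tangent plane of~$O$. Every endomorphism $M$ of~$\R^7$ gives a variation $\dot{\psi} = M \cdot \psi$. Up to sign, its effect on $\tau(V)$ is that of tilting $V$ by $v \mapsto (M \pr v)^\perp$. Since $\partial_s^\perp$ and $\partial_s^\top$ are non-zero, $V \to \R^7$ is injective and $\R^7 \to V^\perp$ is surjective. So every tilt occurs, and hence every element of~$E_V$.

We may add to $M$ any endomorphism with values in $V \cap \R^7$ without changing the tilt. Its trace on $\pr V$ is arbitrary, and $\psi \vert_{\pr V} \ne 0$ by \eqref{eq:energy}. So we can arrange that $\dot{\psi} \vert_{\pr V} = 0$. Hence every section of~$E$ with compact support in~$O$ comes from an exact variation, and not all of these sections are orthogonal to~$e$.
\end{proof}

\subsection{Differential and Continuation Maps}

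With compactness and transversality in hand, the rest of Floer's construction uses only ellipticity and the invertibility of the self-adjoint operators~$\tilde{D}$. We follow \cite[Lecture~3]{Sal99} and \cite[Chapter~4]{Don02}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i)--(iv)]
Unobstructed associative submanifolds are isolated, so (i) follows from compactness.

By \eqref{eq:energy} and the uniform bounds, a $\delta$-standard Cayley submanifold of degree one with small energy on an interval $[s_0 - 1, s_1 + 1]$ is $C^\infty$-close on $[s_0, s_1]$ to one of the finitely many cylinders $\R \times Y$. There it is the graph of a small solution of $\partial_s u + \tilde{D} u = \mathcal{Q}(u)$, with $\mathcal{Q}$ at least quadratic in the $1$-jet of~$u$. As $\tilde{D}$ is self-adjoint and invertible, $u$ decays exponentially away from $s_0$ and~$s_1$. In particular, finite energy implies asymptotically cylindrical ends. Together with Proposition~\ref{prop:compact}\,(c), this proves~(ii).

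It also follows that the trajectories which are not $\R$-invariant have energy bounded away from zero. So a sequence of trajectories with bounded energy has a subsequence that converges, after translations, to a finite chain of asymptotically cylindrical Cayley submanifolds, uniformly along the necks. Energy and index are additive. Each member of the chain is again a trajectory. Indeed, it has degree one, it has no compact component, and its two ends lie in the same component because the degree of a component is constant. Its compact parts are isotopic to parts of the approximating trajectories, so the image of its fundamental group is cyclic. Each non-invariant member has index at least~$1$, which proves~(iii).

Conversely, let $X_1$ and $X_2$ be unobstructed trajectories with a common end~$Y$. Joining them along a neck of length~$l$ gives an approximate solution with error $O(\mathrm{e}^{- c l})$. Since $\partial_s + \tilde{D}$ is invertible, splicing the right inverses gives a right inverse in unweighted H\"older spaces that is bounded independently of~$l$. The Implicit Function Theorem then describes all solutions in a $C^{1, \alpha}$-neighbourhood whose size is independent of~$l$. They correspond to pairs of small deformations of $X_1$ and~$X_2$. Convergence to a chain is uniform along the necks, so every trajectory near the chain arises in this way. The glued solutions are trajectories by van Kampen's Theorem, since the images of $\pi_1(X_1)$ and $\pi_1(X_2)$ both equal that of~$\pi_1(Y)$.

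Hence the trajectories of index~$2$ with given ends and energy form, modulo translation, the interior of a compact $1$-manifold. Its boundary consists of the chains of two trajectories of index~$1$. This proves~(iv).
\end{proof}

\begin{lemma} \label{lem:continuation}
Let $\psi_-$ and $\psi_+$ be regular coclosed structures on~$U_k$ with the same period class, both $C \eps$-adiabatic with respect to the same metric~$g^\lambda$. Then their Floer complexes are chain homotopy equivalent, compatibly with free homotopy classes.
\end{lemma}

\begin{proof}
Let $\chi(s)$ increase from $0$ to~$1$ on $[-1, 1]$, and let $\psi_s := \psi_- + \chi(s) (\psi_+ - \psi_-)$. The $\Spin(7)$-structure $\D s \wedge \varphi_s + \psi_s$ is $\eps_1$-adiabatic, so Proposition~\ref{prop:compact} applies to its trajectories. Arbitrary variations of a $\Spin(7)$-structure realise all compactly supported sections of~$E$ \cite[Section~4]{Ohs15}. By unique continuation, a generic small perturbation over $[-1, 1]$ therefore makes all trajectories unobstructed.

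Write $\psi_+ - \psi_- = \D\gamma$, and let $\Psi := \psi_- + \D(\chi \gamma)$. The volume of a trajectory~$X$ over $[-1, 1]$ is uniformly bounded. So $\int_X \Psi$ differs by a bounded amount from the sum of the energies of the two ends of~$X$. In particular, it is bounded below, and an upper bound for it gives convergence to chains. Counting the trajectories of index~$0$ with weights $q^{t^{-2} \int_X \Psi}$ thus defines a $\Lambda$-linear map. By the gluing argument above, applied in index~$1$, it is a chain map.

Define the reverse map in the same way. Consider a generic one-parameter family of structures that starts at the constant path $\psi_-$ and ends with paths that stay at $\psi_+$ for longer and longer times. We can take these to be $\R$-invariant outside two intervals of bounded length, so the same bounds hold uniformly. Counting the trajectories of index~$-1$ in this family gives a chain homotopy from the composite to the identity. The other composite is treated in the same way. The two ends of any trajectory generate the same cyclic subgroup, so all these maps preserve free homotopy classes.
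\end{proof}

\subsection{Computation of the Homology}
\label{subsec:computation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(v)]
Since $\varphi_0$ is $\eps$-adiabatic, $\abs{\xi - [\omega]} \le C \eps$. Choose a closed form on~$L$ in the class~$\xi$ that is $C \eps$-close to~$\omega$ in~$C^{10}$. Pull it back to~$L_k$ and add a small generic exact form, and call the result~$\omega'$. For each~$\lambda$, choose a metric on~$L_k$ that is $C \eps$-close to~$g^\lambda$ and satisfies $\mathord\ast \D\theta = \omega'$ and $\abs{\D\theta} = a_\lambda$. Its conformal structure on the fibres may be chosen generically. Let $\psi_t^\lambda$ be the $4$-form on~$U_k$ of the corresponding model \eqref{eq:model}.

We have $\abs{\D\psi_t^\lambda} \le C$. The pull-back of $\psi_t^\lambda$ to~$Q$ is $t^2 \omega' \wedge \omega_1$. This is closed, because $\D\omega_1$ has horizontal degree~$2$ and $\dim L = 3$. Let $H$ be the homotopy operator of the radial retraction onto~$Q$, and put
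\begin{equation*}
  \psi^\lambda := \psi_t^\lambda - H(\D\psi_t^\lambda) \, .
\end{equation*}
Then $\psi^\lambda$ is closed, has period class~$\xi$, and agrees with $\psi_t^\lambda$ at all points of~$Q$. The correction is $O(h)$, and so are its derivatives at the scale~$t$. Hence $\psi^\lambda$ is $C \eps$-adiabatic with respect to $g^{\lambda'}$ whenever $\abs{\lambda - \lambda'} \le \eps$. By finitely many applications of Proposition~\ref{prop:generic} and Lemma~\ref{lem:continuation}, it suffices to show that $\psi^1$ is regular and has the required homology.

Since $a_1 = 1$, the almost complex structure~$J'$ of the last model is of the type used in Section~\ref{subsec:HF}, and the pair $(\omega', J')$ is generic. By Propositions~\ref{prop:compact} and~\ref{prop:exact}, every trajectory of~$\psi^1$ is $Q \vert_\Sigma$ for a connected embedded $J'$-holomorphic curve~$\Sigma$ of degree one, which is a section by positivity of intersections. Likewise, the generators are the sphere bundles over the closed orbits that wind once around~$L_k$. Conversely, each such orbit gives a generator, and each $J'$-holomorphic section between orbits gives a trajectory.

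By Proposition~\ref{prop:exact}, all of these are unobstructed, and the indices agree. Finally, $\mathcal{E}(Q \vert_\Sigma) = t^2 \int_\Sigma \omega'$. So the Floer complex of~$\psi^1$ is the complex that defines $\HF(f^k, \xi)$.
\end{proof}

The theorem has a consequence for the unperturbed structure. Let $N(f^k)$ be the Nielsen number, that is, the number of Nielsen classes of non-zero index.

\begin{corollary} \label{cor:existence}
Let $\varphi_0$ be as in Theorem~\ref{thm:main}. For every $k \ge 1$, its pull-back to~$U_k$ has at least $N(f^k)$ embedded associative submanifolds of degree one.
\end{corollary}

\begin{proof}
A Nielsen class of non-zero index gives a non-zero summand of $\HF(f^k, \xi)$. So it contains a generator for every regular structure. Let the regular structures converge to~$\varphi_0$, and apply Proposition~\ref{prop:compact}.
\end{proof}

\section{Examples}
\label{sec:examples}

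Every fibration $\theta$ is harmonic for some metric, so the forms $\psi^\lambda$ of Section~\ref{subsec:computation} give coclosed examples for every mapping class~$f$. In this section, we show that Theorem~\ref{thm:main} applies to compact manifolds with torsion-free $G_2$-structures.

\subsection{Joyce--Karigiannis Manifolds}

Let $M$ be a compact $7$-manifold with a torsion-free $G_2$-structure, and let $\iota$ be a non-trivial involution preserving it. Suppose that the fixed-point set is non-empty and has a nowhere vanishing harmonic $1$-form. By \cite[Theorem~1.1]{JK21}, gluing in a bundle of Eguchi--Hanson spaces gives a resolution~$N$ of $M / \langle \iota \rangle$ with torsion-free $G_2$-structures $\tilde{\varphi}_t$ for all small $t > 0$. Their holonomy is $G_2$ if $\pi_1(N)$ is finite.

Let $L$ be a component of the fixed-point set on which the $1$-form is a multiple of~$\D\theta$, with $\theta$ as in Section~\ref{subsec:statement}. We rescale $t$ by a constant so that the exceptional spheres have area asymptotic to $t^2 \abs{\D\theta}$.

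\begin{proposition} \label{prop:JK}
For every small $\eps > 0$, there are $\rho, t_0, \mathcal{E}_0 > 0$ such that the following holds for $t < t_0$.
\begin{compactenum}[(i)]
  \item The restriction of $\tilde{\varphi}_t$ to $U = \{d \le \rho\}$ is $\eps$-adiabatic. So Theorem~\ref{thm:main} applies to generic small exact perturbations of its $4$-form, and Corollary~\ref{cor:existence} applies to $\tilde{\varphi}_t$ itself.
  \item Let $\varphi$ be a $G_2$-structure on~$N$ that is $\eps$-close to~$\tilde{\varphi}_t$ and $\eps$-adiabatic on~$U$. Let $X \subseteq \R \times N$ be a connected, asymptotically cylindrical Cayley submanifold whose ends lie in~$U$ and have degree one. If $\mathcal{E}(X) < \mathcal{E}_0$, then $X \subseteq \R \times U$.
\end{compactenum}
\end{proposition}

\begin{proof}
The construction in \cite[Sections~4 and~6]{JK21} produces a closed $G_2$-structure $\varphi_t^N$ and a closed approximation to its $4$-form. Their leading terms near~$Q$ are those of the model \eqref{eq:model}, after rescaling the fibres and reversing the orientation of~$S$. They differ from the model by $O(d) + o(1)$ as $t \to 0$. On a set $\{d \le K t\}$ with $K$ fixed, the differences are finite sums of fixed smooth forms multiplied by powers of~$t$, each of norm~$O(t)$. So there they are $O(t)$ together with all derivatives at the scale~$t$.

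The torsion-free structure is $\tilde{\varphi}_t = \varphi_t^N + \zeta$, where $\norm{\zeta}_{C^0} \to 0$ by \cite[Theorem~11.6.1]{Joy00}. The form $\zeta$ is obtained by solving the equation of \cite[Theorem~10.3.7]{Joy00}, which gives
\begin{equation*}
  \D\zeta = 0 \quad \text{and} \quad \D^\ast \zeta = \D^\ast \bigl( (1 + \tfrac{1}{3} \langle \zeta, \varphi_t^N \rangle) \vartheta \bigr) + \mathord\ast \D \mathcal{Q}(\zeta) \, .
\end{equation*}
Here $\mathcal{Q}$ is a pointwise function that vanishes to second order, and the error form~$\vartheta$ is $O(t)$ on $\{d \le K t\}$, together with its scaled derivatives. For small $\zeta$ and~$\vartheta$, this system is a small perturbation of the operator $\D \oplus \D^\ast$, whose symbol is injective. Interior estimates at the scale~$t$ give $t^j \abs{\nabla^j \zeta} \to 0$ on each set $\{d \le K t\}$. Choosing first $\rho$ and then $t_0$ small proves~(i).

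For (ii), let $\chi(s) \ge 0$ be a cut-off function of a unit interval, and let $Y$ be an end of~$X$. Since $\tilde{\varphi}_t$ is closed,
\begin{equation*}
  (1 - C \eps) \int_X \chi \, \vol_X \le \int_X \chi \, \D s \wedge \tilde{\varphi}_t + \mathcal{E}(X) \le C \, \vol(Y) + \mathcal{E}(X) \le C t^2 + \mathcal{E}(X) \, .
\end{equation*}
If $X$ leaves $\R \times U$, then it has a point with $d = \rho / 2$. The local estimate of Lemma~\ref{lem:volume}\,(i) then bounds the left-hand side below by $c \rho^4$ for a suitable interval. So we may take $\mathcal{E}_0 := \frac{1}{2} c \rho^4$, after decreasing~$t_0$.
\end{proof}

\subsection{A Manifold with Holonomy \texorpdfstring{$G_2$}{G2} Constructed from a Sextic Curve}

In \cite[Example~7.2]{JK21}, a compact manifold with holonomy~$G_2$ is obtained by resolving $(T^3 \times \mathrm{K3}) / \Z_2^2$, where the K3 surface is the double cover of the projective plane branched over the Fermat sextic~$F$. The singular locus has components $L = S^1 \times F$ with a product metric, and we take $\theta$ to be the coordinate on the circle. Here $F$ has genus~$10$, and $f$ is the identity.

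So the Floer homology of the associative submanifolds of degree one is $\HF(\mathrm{id}, \xi)$. By \cite{LO95}, this is the Novikov homology of~$F$ for the component of~$\xi$ in $H^1(S^1) \otimes H^1(F)$. It has rank~$22$ if that component vanishes, and rank~$18$ otherwise. In particular, every regular perturbation has at least $18$ such associative submanifolds near~$L$.

\section{Relation to Seiberg--Witten Invariants}
\label{sec:SW}

The results of Section~\ref{sec:small} also apply to a closed symplectic $4$-manifold~$B$. There the count of pseudoholomorphic curves is the Gromov invariant $\mathrm{Gr}$ of Taubes. If $b^+(B) > 1$, then $\mathrm{Gr}(A)$ is, up to sign, the Seiberg--Witten invariant of the canonical $\mathrm{spin}^c$-structure twisted by the class~$A$ \cite{Tau00}. A relation of this kind for thin associative submanifolds with boundary was studied in \cite{LWZ13}. We write $K_B$ for the canonical class.

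\begin{theorem} \label{thm:closed}
In Section~\ref{subsec:EH}, let $B$ be closed and connected with torsion-free homology, and let $A \in H_2(B; \Z)$ satisfy $A \cdot A = K_B \cdot A$. Suppose that every $J$-holomorphic cycle in the class~$A$ is an embedded curve~$\Sigma$ with multiplicity one and invertible~$D_\Sigma$.

If $\eps$ is small, then a generic $\eps$-adiabatic $\Spin(7)$-structure has finitely many Cayley cycles in the class $[Q \vert_A]$. They are smooth, embedded, and unobstructed, and their number is congruent to $\mathrm{Gr}(A)$ modulo~$2$.
\end{theorem}

\begin{proof}
A cycle~$T$ in this class has $\varpi_\ast T = 0$ and $[\Gamma_T] = A$. So Lemma~\ref{lem:volume}\,(ii) with $\chi = 1$ bounds $\mu_T(B)$. Every limit in Proposition~\ref{prop:limit} is smooth with multiplicity one by hypothesis. By Theorem~\ref{thm:regularity}, all Cayley cycles in the class are therefore $\delta$-standard for small~$\eps$. So they form a compact set of submanifolds over any compact family of such structures.

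Each of them is a graph~$X$ over $Q \vert_\Sigma$, where $\Sigma$ is a nearly holomorphic embedded surface in the class~$A$. We have $\chi(X) = 2 \chi(\Sigma)$, $\sigma(X) = 0$, and $[X] \cdot [X] = - 2 A \cdot A$. The index formula for closed Cayley submanifolds \cite[Section~3.2]{Ohs15} and the adjunction formula give
\begin{equation*}
  \ind D = \chi(\Sigma) + 2 A \cdot A = A \cdot A - K_B \cdot A = 0 \, .
\end{equation*}
For a generic structure, the moduli space is thus a finite set of unobstructed points. For~$\Phi_t$, it is also unobstructed, and it is the set of $J$-holomorphic curves in the class~$A$, by Proposition~\ref{prop:exact}. Each of these curves contributes $\pm 1$ to $\mathrm{Gr}(A)$. A generic path of $C \eps$-adiabatic structures gives a compact $1$-manifold whose boundary is the union of the two moduli spaces.
\end{proof}

The hypothesis holds, for example, if $[\beta] = K_B$, $A$ is dual to~$K_B$, and $J$ is generic. Indeed, each component $\Sigma_i$ of a cycle in this class then satisfies $\Sigma_i \cdot \Sigma_i \ge K_B \cdot \Sigma_i > 0$, and $A \cdot A = K_B \cdot A$ forces the components to be disjoint, embedded, and of multiplicity one and index zero.

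Torsion-free $\Spin(7)$-structures on resolutions by bundles of Eguchi--Hanson spaces were constructed by Majewski \cite{Maj25}. We have not verified Definition~\ref{def:adiabatic} for them.

\end{document}
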